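# A non-generation theorem for curves of bounded genus on abelian threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nori and Bardelli showed that, on a very general abelian threefold, curves of genus three span an infinite-dimensional space of one-cycles modulo algebraic equivalence. We prove that they do not span the whole space, and that no bound on the genus suffices: each genus $g\ge4$ contributes infinitely many new independent classes. More generally, generation by curves of bounded genus fails for every complex abelian threefold depending on at least two moduli.

## § 0. Introduction

Griffiths [Gri] discovered that a homologically trivial one-cycle on a threefold need not be algebraically trivial, and Ceresa [Ce] found such cycles on Jacobians. Clemens [Cl] then proved that one-cycles modulo algebraic equivalence form a group of infinite rank on a very general quintic threefold. Schoen [Sch] obtained infinite rank for elliptic modular threefolds, Nori [N] and Bardelli [Ba] for the very general abelian threefold, and Voisin [V] for very general non-rigid Calabi–Yau threefolds.

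In several of these theorems the degrees of the curves grow but their genus does not. Clemens uses rational curves, Schoen elliptic curves, and Nori and Bardelli curves of genus three. Genus three also underlies the later results of Rosenschon–Srinivas [RS], Totaro [T] and Shnidman–Sweeting [SS]. This leaves two questions. Do the cycles of Nori and Bardelli generate the rational Griffiths group of the very general abelian threefold? And are the one-cycles on a smooth projective variety always generated, modulo algebraic equivalence, by curves of bounded geometric genus? The second property holds for surfaces, and for rationally connected varieties by Tian–Zong [TZ]. We know of no earlier example where it fails.

Here we answer both questions in the negative (Theorem 5 and Remark 6). Following Nori, we distinguish cycles by the divisors in moduli along which they ramify. Using o-minimality, we confine the jets of the divisors arising in genus at most $g$ to a closed set of bounded dimension (Theorem 4). We then construct curves of higher genus whose divisors escape this set.

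The curves come from the density method of Colombo–Pirola [CP], applied where its period map degenerates. The local computations adapt those of Colombo–Pirola–Tortora [CPT] on Schiffer variations, and of Harris [H] and Collino–Pirola [CoP] on the Ceresa cycle. The argument on first integrals in Step 3 is of the kind used in [BCFN].

## § 1. Notation and preliminaries

For a smooth projective variety $X$, let $A_1(X)$ be the group of one-cycles modulo algebraic equivalence, tensored with $\mathbb Q$. Let $\Gamma_g\subseteq A_1(X)$ be the span of the irreducible curves of geometric genus at most $g$.

From now on $X$ is a complex abelian threefold, and $s=s(X)$ is the least transcendence degree over $\mathbb Q$ of a field of definition of $X$. Thus $s\le6$, with equality for very general $X$.

Choose a polarization and a level structure on $X$. Let $B$ be the smooth locus of the $\overline{\mathbb Q}$-Zariski closure of its point in the fine moduli space. We view $B$ as a complex variety. It has dimension $s$ and carries a family $\{X_b\}_{b\in B}$. A field isomorphism $\mathbb C\cong\overline{\mathbb C(B)}$ identifies $X$ with the geometric generic fibre of this family, and respects $A_1(X)$ and the $\Gamma_g$. In this way the absolute Galois group of $\mathbb C(B)$ acts on $A_1(X)$.

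Let $E=\mathbb C^6$, with its standard rational symplectic form, and let $L$ be its Lagrangian Grassmannian. Locally on $B$ we identify $H^1(X_b,\mathbb Q)$ symplectically with $E_{\mathbb Q}$. The map $b\mapsto F_b=H^{1,0}(X_b)$ is then a local embedding into $L$. The subspaces $F_b$ are *positive*: $i\langle v,\bar v\rangle>0$ for $0\neq v\in F_b$.

**Remark 1.** A class in $A_1(X)$ is *unramified* along a prime divisor $\Delta\subset B$ if all inertia groups above $\Delta$ fix it. Such classes form a subspace, and any given class is ramified along only finitely many divisors.

Concretely, represent the class by a cycle over a finite Galois extension of $\mathbb C(B)$. Let $B'$ be the normalization of $B$ in this extension, and spread the cycle out to a family $Z_{b'}$ over a Zariski open subset of $B'$. Let $\Delta'$ be a prime divisor above $\Delta$. Near a general point of $\Delta'$, the map $B'\to B$ and a generator $\sigma$ of the inertia group have the form
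$$(v,z')\mapsto(v^n,z'),\qquad \sigma(v,z')=(e^{2\pi i/n}v,z').$$
If $\sigma$ fixes the class, then $Z_{b'}$ and $Z_{\sigma b'}$ have the same class in $A_1(X_b)$ for Zariski general $b'$. Conversely, it suffices to have this equality on a non-empty Euclidean open set, since such a set contains very general points.

**Remark 2.** *Definable* will mean definable in $\mathbb R_{\rm an,exp}$. This structure is o-minimal and admits analytic cell decomposition [DM]. The dimension of a definable set does not increase under closure or under definable maps ([D], Ch. 4). We also use Hardt's theorem: the target of a continuous definable map has a finite definable partition such that the map is topologically a product over each piece ([D], Ch. 9).

**Remark 3.** Fix $h\ge4$. Let $H=\mathbb C^{2h}=E\oplus E^\perp$ be the standard symplectic space, $G=Sp(H)$, and $\mathfrak g$ its Lie algebra. Identify $\mathfrak g^*$ with $\operatorname{Sym}^2H$ by $(a\cdot b)(\xi)=\langle\xi a,b\rangle$. The variety $I\supset L$ of isotropic $3$-dimensional subspaces of $H$ has dimension $6h-12$, and
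$$T_V^*I=V\cdot V^\perp\subset\mathfrak g^*.$$
The positive subspaces form a single open orbit of $G(\mathbb R)$.

Let $M$ be the moduli space of non-hyperelliptic curves of genus $h$ with symplectic level $3$ structure. Let $N\to M$ be the bundle of pairs $x=(C,V)$, where $V$ is a $3$-dimensional subspace of $\Omega=H^0(K_C)$. Then $\dim N=6h-12$. A local symplectic marking of $H^1(C,\mathbb Z)$ defines a local period map
$$P:N\longrightarrow I,\qquad (C,V)\mapsto V.$$
The differential $dP$ is injective on the vertical tangent space $\operatorname{Hom}(V,\Omega/V)$, and the image of that space has annihilator $V\cdot\Omega$. On $V\cdot\Omega$, the codifferential is, up to a constant, the multiplication
$$m:V\cdot\Omega\longrightarrow H^0(2K_C)=T_C^*M.$$
Hence $\ker m$ is the annihilator of the image of $dP$. Both the source and the target of $m$ have dimension $3h-3$.

We call $x$ a *fold point* if $dP$ has corank one and $\det dP$ has non-zero derivative along $\ker dP$. We then write $q_x$ for a generator of $\ker m$. The second condition says that $q_x$ does not vanish on the second derivative of $P$ along a curve tangent to $\ker dP$.

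Near a fold point, $P$ has the form $(u,w)\mapsto(t,w)=(u^2,w)$. Its branch locus $\Sigma=\{t=0\}$ has conormal vector $q_x$. Since the Gauss–Manin connection is algebraic, the fold points form a smooth locally closed algebraic hypersurface of $N$, if there are any.

## § 2. Non-generation theorems

Let $U\subset B$ be a ball, relatively compact in a holomorphic chart with coordinates $z=(z',z_s)$. The *$k$-jet* of a hypersurface germ $z_s=\varphi(z')$ consists of its base point and the derivatives of $\varphi$ of orders $1,\dots,k$. These jets form a manifold $J^k(U)$. A *jet of a divisor* $\Delta$ is the jet of any such germ contained in $\Delta\cap U$.

**Theorem 4.** *Let $s\ge2$ and $g\ge1$. Put $d=12g-15$ if $s=6$ and $g\ge3$, and $d=12g$ otherwise. For every $U$ and $k$ there is a closed definable set $\mathcal J\subset J^k(U)$ with*
$$\dim_{\mathbb R}\mathcal J\le d+2s-1$$
*that contains all $k$-jets of all prime divisors along which some element of $\Gamma_g$ is ramified.*

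The bound depends neither on $k$ nor on the degrees of the curves. Closedness is essential, since only countably many divisors are involved.

*Proof of Theorem 4.* It suffices to treat classes of irreducible curves. There are no rational curves in $X$. A curve of genus one is a translate of the image of an endomorphism. It is unramified, because inertia acts trivially on the Tate module. Taking a finite union of sets $\mathcal J$, we may therefore consider only curves of genus exactly $g\ge2$. If $s=6$, then $X$ is simple, so $g\ge3$.

Let $\Lambda$ be the space of linear maps $\lambda=(\lambda',\lambda''):E_{\mathbb R}\to\mathbb R^g\oplus\mathbb R^g$. If $s=6$, keep only the symplectic maps. In both cases $\dim\Lambda=d$.

Consider the Kuranishi family $\{C_t\}$ of a stable curve of genus $g$, with smooth fibres exactly where $t_1\cdots t_r\ne0$ ([ACG], Ch. X–XI). By the Picard–Lefschetz formula and the nilpotent orbit theorem, its period matrix in a suitable symplectic basis is
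$$\tau(t)=\tau_0(t)+\sum_{j\le r}\frac{\log t_j}{2\pi i}\,Q_j .$$
Here $\tau_0$ is holomorphic and the $Q_j$ are positive semidefinite integer matrices. Write a cohomology class as the pair $(a',a'')$ of its $A$- and $B$-periods. It lies in $H^{1,0}(C_t)$ exactly when $a''=\tau(t)a'$, and the $j$-th monodromy changes $a''$ by $\pm Q_ja'$. Finitely many polydiscs $T$, each relatively compact in the base of such a family, cover $\overline M_g$.

Choose one of these polydiscs and a subset $R\subseteq\{1,\dots,r\}$. For each $j\le r$ outside $R$, choose one of the slits $\mathbb R_{\ge0}$, $\mathbb R_{\le0}$ in the $t_j$-plane, with a fixed branch of $\log t_j$. Let $T'\subset T$ be the complement of these slits and of $t_1\cdots t_r=0$. If $Q_j\lambda'=0$ for all $j\in R$, then $\lambda$ defines a flat family of maps $E\to H^1(C_t,\mathbb C)$ over $T'$. The set
$$\mathcal W=\{(\lambda,b,t)\in\Lambda\times U\times T' :\ Q_j\lambda'=0\ \text{for } j\in R,\ \ \lambda(F_b)\subset H^{1,0}(C_t)\}$$
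is definable, because the logarithms with $j\in R$ do not occur in $\tau(t)\lambda'$.

Apply Hardt's theorem to $\mathcal W\to\Lambda\times U$. Call $(\lambda,b)$ *bad* if $b$ is not interior to the fibre over $\lambda$ of any piece of the partition. Let $\mathcal B$ be the set of pairs that are bad for at least one of the finitely many choices of $T'$ and $R$. Each fibre $\mathcal B_\lambda$ has empty interior, so
$$\dim\mathcal B_\lambda\le2s-1,\qquad \dim\mathcal B\le d+2s-1 .$$

Now let $f:C\to X$ be the normalization of a curve of genus $g$ whose class is ramified along $\Delta$. In the notation of Remark 1, choose $B'$ so that $f$ is defined over its function field and $C$ has stable reduction above $\Delta$. Choose $\Delta'$ so that $\sigma$ moves the class. Let $b_0'$ be a general point of $\Delta'$, with image $b_0\in U$.

Near $b_0'$, the stable family is induced by a holomorphic map $\kappa$ to one of our polydiscs. Let $R$ be the set of $j\le r$ with $t_j(\kappa(b_0'))=0$. For $j\in R$, the function $t_j\circ\kappa$ is a unit times $v^{n_j}$ with $n_j>0$. For a suitable choice of slits, $\kappa$ maps all nearby points off $\Delta'$ into $T'$.

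The map $\lambda=f^*$ is invariant under monodromy around $\Delta'$, so $\sum_{j\in R} n_jQ_j\lambda'=0$. Semidefiniteness gives $Q_j\lambda'=0$ for every $j\in R$. If $s=6$, the pull-back of the intersection form by $\lambda$ vanishes on an open set of Lagrangians. It is therefore a multiple of the form on $E$, and the multiple is positive because $f$ is not constant. Thus in all cases $c\lambda\in\Lambda$ for some $c>0$.

We claim that $b_0\in\mathcal B_{c\lambda}$. Otherwise $\mathcal W_{c\lambda}\to U$ is a product near $b_0$. For $b'=(v,z')$ near $b_0'$ and off $\Delta'$, rotating $v$ gives a path in $\mathcal W_{c\lambda}$ from $(b,\kappa(b'))$ to $(b,\kappa(\sigma b'))$. By the product structure, these points are also joined by a path inside the fibre over $b$.

Along that path, $\lambda$ is an integral morphism of Hodge structures. So it defines morphisms $C_t\to X_b$, unique up to translation, which can be chosen to vary continuously. Their image cycles stay in one connected component of the Chow variety. By Remark 1, $\sigma$ fixes the class, a contradiction.

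The same argument applies to the nearby points of $\Delta'$, with the same $\lambda$. Hence a whole neighbourhood of $b_0$ in $\Delta$ lies in $\mathcal B_{c\lambda}$.

Finally, decompose $\mathcal B$ into analytic cells $\mathcal C$, with the coordinates of $\lambda$ first. Near each point of a dense subset, $\Delta\cap U$ lies in a single real submanifold $\mathcal C_\lambda$, of dimension $2s-2$ or $2s-1$.

In the first case $\Delta$ locally equals $\mathcal C_\lambda$. In the second, its tangent space is $T\mathcal C_\lambda\cap iT\mathcal C_\lambda$. The first derivatives of $\varphi$ are then the slopes of this distribution, and the higher ones are found by differentiating the slopes along the distribution. In either case, the $k$-jet of $\Delta$ at $b$ is the value at $(\lambda,b)$ of a definable function on a subset of $\mathcal C$, and this function does not depend on $\Delta$.

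Let $\mathcal J$ be the closure of the union of the images of these finitely many functions. It has dimension at most $\dim\mathcal B$, and by continuity it contains all jets of $\Delta$. $\square$

**Theorem 5.** *Let $X$ be a complex abelian threefold.*

**a)** *If $s(X)\ge2$, then $\Gamma_{2g+3}/\Gamma_g$ is infinite-dimensional for every $g\ge1$.*

**b)** *If $s(X)=6$, then $\Gamma_{g+1}/\Gamma_g$ is infinite-dimensional for every $g\ge3$.*

**Remark 6.** *i)* The rational Griffiths group has finite codimension in $A_1(X)$, so the same statements hold for its intersections with the $\Gamma_g$. The cycles of Nori and Bardelli, which are images of Ceresa cycles under isogenies, lie in $\Gamma_3$. They therefore span a subspace of infinite codimension.

*ii)* If a smooth projective variety $X'$ maps onto an $X$ with $s(X)\ge2$, then $A_1(X')$ is not spanned by curves of bounded genus. Indeed, push-forward is surjective and does not increase the genus. Examples are the cube of a very general curve of genus three, and any product of three elliptic curves two of which have algebraically independent $j$-invariants.

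*iii)* The proof needs divisors of positive dimension in $B$. It gives no information when $s\le1$.

*Proof of Theorem 5.* Put $h=2g+3$ in case a) and $h=g+1$ in case b).

***Step 1.*** It is enough to establish the following property.

> (★) For every proper Zariski closed set $B_1\subset B$ there is a prime divisor $\Delta\not\subset B_1$ along which all elements of $\Gamma_g$ are unramified and some element of $\Gamma_h$ is ramified.

*Proof of Step 1.* Suppose that $\Gamma_g$ and finitely many further classes span $\Gamma_h$. Let $B_1$ be the union of the divisors along which those further classes ramify. Then (★) fails for $B_1$. $\square$

To prove (★), we find folds of the period map (Step 2) and show that they cut out many different hypersurface germs in $B$ (Steps 3 and 4). We then select one that avoids $\mathcal J$ (Step 5) and produce a cycle ramified along it (Step 6).

***Step 2.*** There is a smooth irreducible locally closed hypersurface $D\subset N$, dominating $M$, whose points $x=(C,V)$ are fold points with $V$ base point free and $q_x\notin\operatorname{Sym}^2V$. Moreover, some $x\in D$ satisfies
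$$q_x\notin V\cdot(V\oplus\overline V)^\perp .\tag{1}$$

*Proof of Step 2.* We use Petri's construction ([ACGH], Ch. III). Let $C$ be any non-hyperelliptic curve of genus $h$, and let $\mathfrak d=p_1+\dots+p_{h-2}$ be general. Then $\Omega_0=H^0(K_C-\mathfrak d)$ is a base point free pencil of sections of $K_C-\mathfrak d$, and $h^0(\mathfrak d)=1$. The base point free pencil trick gives an isomorphism
$$\Omega_0\cdot\Omega\ \xrightarrow{\ \sim\ }\ H^0(2K_C-\mathfrak d).\tag{2}$$
Choose $\theta_i\in\Omega$ vanishing at $p_j$ exactly for $j\neq i$.

If $\omega\in\Omega$ vanishes at no $p_i$, then $m$ is surjective for $V=\Omega_0+\mathbb C\omega$. So the degeneracy locus of $dP$ contains no fibre of $N\to M$, and each of its hypersurface components dominates $M$.

Let $I_2\subset\operatorname{Sym}^2\Omega$ be the space of quadrics through the canonical curve. By (2), for $\omega\in H^0(K_C-p_i)$ there is a unique $q_i(\omega)\in I_2$ congruent to $\theta_i\cdot\omega$ modulo $\Omega_0\cdot\Omega$. Every element of $I_2$ is congruent to a combination of the $\theta_i\cdot\theta_j$ with $i\ne j$. Hence the $q_i(\theta_j)$ span $I_2$. It also follows that the $q_1(\omega)$ are exactly the elements of $I_2$ vanishing on the linear span of $p_2,\dots,p_{h-2}$. This last space does not depend on $p_1$.

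The second Gaussian map $\mu:I_2\to H^0(4K_C)$ is given locally by $\mu(\sum\alpha_j\cdot\beta_j)=\sum\alpha_j'\beta_j'$. Now take $C$ trigonal. Let $a_1,a_2$ span its $g^1_3$, and let $b_1,b_2$ be independent sections of $K_C-g^1_3$. The value of $\mu$ on
$$(a_1b_1)\cdot(a_2b_2)-(a_1b_2)\cdot(a_2b_1)$$
is, up to sign, the product of the two Wronskians. So $\mu\ne0$. After renumbering the points and moving $p=p_1$, we may assume that $\omega\mapsto\mu(q_1(\omega))(p)$ is a non-zero linear form on $H^0(K_C-p)$.

Give $\Omega$ the Hermitian product $(\alpha,\beta)=i\int\alpha\wedge\bar\beta$, and take $\theta_1$ orthogonal to $\Omega_0$. Let $k_p$ span the orthogonal complement of $H^0(K_C-p)$. We have $k_p(p_2)=0$ if and only if $k_{p_2}(p)=0$, so we may also assume $k_p(p_2)\ne0$. Then $\theta_1$ is not a multiple of $k_p$.

The linear forms $\mu(q_1(\omega))(p)$, $(\omega,\theta_1)$ and $\omega(p_j)$ for $j\ge2$ are thus non-zero on $H^0(K_C-p)$, and they all vanish on $\Omega_0$. Choose $\omega_3\in H^0(K_C-p)$, orthogonal to $\Omega_0$, on which none of them vanishes. Put
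$$V=\Omega_0+\mathbb C\omega_3,\qquad x_0=(C,V),\qquad q=q_1(\omega_3).$$
By (2), the image of $m$ is $H^0(2K_C-p)$, so $q$ spans $\ker m$. Since $\theta_1(p)\neq0$, we have $q\notin\operatorname{Sym}^2V$.

View $q$ as a quadratic form on $\Omega^*$. Its value at $(\,\cdot\,,\omega_3)$ is $(\theta_1,\omega_3)(\omega_3,\omega_3)\ne0$. This functional kills $\Omega\cap(V\oplus\overline V)^\perp$, which is the Hermitian complement of $V$. Hence (1) holds at $x_0$.

It remains to see that $x_0$ is a fold point. Let $\zeta$ be a coordinate centred at $p$, and let $C_\epsilon$ be the Schiffer variation obtained by regluing a disc with coordinate $\zeta+\epsilon/\zeta$. Its Kodaira–Spencer class is non-zero. For $\alpha\in V$, let $\alpha_\epsilon$ be the holomorphic form on $C_\epsilon$ with the same $A$-periods. On the gluing annulus it has a primitive
$$\mathcal A_\epsilon=\sum_{n\ge1}a_n(\epsilon)(\zeta+\epsilon/\zeta)^n,\qquad a_1(0)=0 .$$
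The derivative of $\mathcal A_\epsilon$ at $\epsilon=0$ has no pole. So the derivative of $\alpha_\epsilon$ is a holomorphic form on $C$ with zero $A$-periods, and therefore vanishes. In particular $a_1'(0)+3a_3(0)=0$.

For $\beta\in\Omega$ with local primitive $\sum b_n\zeta^n$, Stokes' formula gives
$$\pm\frac{\langle\alpha_\epsilon,\beta\rangle}{2\pi i}=\operatorname{Res}(\mathcal A_\epsilon\beta)=\epsilon^2\big[(a_1'(0)+3a_3(0))b_1+2a_2(0)b_2\big]+O(\epsilon^3)=\tfrac12\epsilon^2\alpha'(p)\beta'(p)+O(\epsilon^3).$$
Consider the curve in $N$ defined by $C_\epsilon$ and the forms $\alpha_\epsilon$. Along it, $P$ has zero first derivative, and $q$ takes on the second derivative a non-zero multiple of $\mu(q)(p)\ne0$. Thus $x_0$ is a fold point.

Take the component of the fold locus through $x_0$. Remove the proper closed subset where $q_x\in\operatorname{Sym}^2V$. Remove also the locus where $V$ has a base point, which has codimension two in $N$. What remains is $D$. Condition (1) is open, so it holds at the points of $D$ near $x_0$. $\square$

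Let $\mathrm{Fr}\to D$ be the algebraic bundle of symplectic frames $e:H\to H^1_{\rm dR}(C)$. For $y=(x,e)$ with $x=(C,V)$, put
$$\pi(y)=e^{-1}(V)\in I,\qquad q(y)=e^{-1}(q_x)\in T^*_{\pi(y)}I\subset\mathfrak g^* .$$
The vector $q(y)$ is defined up to a scalar. The map $\mathrm{Fr}\to D\times I$ is a fibre bundle, and its fibre over $(x,F)$ is a torsor under the connected parabolic group $G_F$.

For $F\in L$, we claim that
$$\text{the vectors } q(y),\text{ for } y \text{ over }(x,F),\text{ span } F\cdot F^\perp. \tag{3}$$
Indeed, $F\cdot F^\perp=\operatorname{Sym}^2F\oplus(F\otimes E^\perp)$ is a sum of two non-isomorphic irreducible modules for $GL(F)\times Sp(E^\perp)$. The span contains the second by Step 2. Applying the unipotent radical of $G_F$ then gives the first.

Let $S\subset L$ be a connected complex submanifold of dimension $s\ge2$, and set
$$Y_S=\{y\in\pi^{-1}(S):\ q(y)\text{ does not vanish on }T_{\pi(y)}S\}.$$
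By (3), this is the complement of a proper analytic subset of a connected manifold. So it is non-empty and connected.

Composing $e$ with a local marking gives an element $\gamma(y)\in G$. The map $(\gamma,\pi)$ identifies $\pi^{-1}(S)$ locally with the hypersurface
$$\{(\gamma,F)\in G\times S:\ t(\gamma F)=0\},$$
where $t$ is the equation of $\Sigma$. The left-trivialized differential of $t(\gamma F)$ in $\gamma$ is $q(y)$, and its differential in $F$ is the restriction of $q(y)$ to $T_FS$. Hence $\gamma$ is a submersion on $Y_S$, and $\pi$ identifies its fibres with the hypersurfaces
$$\Delta_\gamma=\{F\in S:\ \gamma F\in\Sigma\}.$$
These fibres define a foliation of $Y_S$ with leaves of dimension $s-1$. It is the kernel of the Gauss–Manin connection form $\varpi=\gamma^{-1}d\gamma$, so it is algebraic whenever $S$ is.

***Step 3.*** If $S$ is algebraic, every rational function on $Y_S$ that is constant along the leaves is constant.

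*Proof of Step 3.* Let $f=(f_1,\dots,f_n)$ be a transcendence basis of the field of such functions, and suppose $n>0$. For $\xi$ in a basis of $\mathfrak g$, choose rational vector fields $\tilde\xi$ with $\varpi(\tilde\xi)=\xi$. Let $Y'$ be a dense Zariski open set on which all these objects are regular and the $df_j$ are independent.

Locally $f=\bar f\circ\gamma$ and $\tilde\xi f=(\xi\bar f)\circ\gamma$, where $\xi$ acts as a left-invariant vector field. So $\tilde\xi f_j$ is constant along the leaves. It is therefore algebraic over $\mathbb C(f)$, and locally a function of $f$. Thus left-invariant vector fields preserve the distribution $\ker d\bar f$. Their flows are right translations, so this distribution is locally right-invariant.

Put $\mathfrak l_y=\varpi(\ker df_y)$, a subspace of codimension $n$ in $\mathfrak g$. We have shown that $\operatorname{Ad}(\gamma(y))\mathfrak l_y$ is locally constant. In other words, $e\,\mathfrak l_y\,e^{-1}$ is a local subsystem of $\mathfrak{sp}(H^1(C,\mathbb C))$ on $Y'$.

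Since $Y'$ dominates $M$, the image of $\pi_1(Y')$ has finite index in $\pi_1(M)$. Hence the monodromy is Zariski dense in $G$. The adjoint representation is irreducible, so $\mathfrak l_y=0$.

It follows that the leaves in $Y'$ are the connected components of the fibres of $f$, and so are algebraic varieties. On a leaf, $e$ is a flat trivialization of $H^1(C,\mathbb C)$. The period matrix is then a single-valued holomorphic map from the leaf to Siegel space. As Siegel space is isomorphic to a bounded domain, this map is constant.

Therefore $e^{-1}(\Omega)$ is constant on the leaf. Its intersection with $E$ is isotropic and contains $\pi(y)$, so it equals $\pi(y)$. Thus $\pi$ is constant on the leaf. But $\pi$ is an immersion on leaves, and these have dimension $s-1\ge1$. This is a contradiction. $\square$

For $y\in Y_S$, let $R_k(y)\subset\mathfrak g^*$ be the span of the derivatives of order at most $k$ of $q$ along the leaf at $y$. This does not depend on how $q$ is normalized. The union $R(y)$ of the $R_k(y)$ is the span of the values of $q$ on any small connected neighbourhood of $y$ in its leaf. Let $\rho(S)$ be the maximum of $\dim R(y)$.

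***Step 4.*** For every $S$ as above, $\rho(S)\ge6h-12$. If $s=6$, then $\rho(S)\ge12h-15$.

*Proof of Step 4.* First let $S$ be algebraic. For large $k$, the equality $\dim R_k(y)=\rho(S)$ holds on a dense Zariski open set. There $R=R_k$ is a morphism to a Grassmannian, locally constant along the leaves. By Step 3 it is constant.

Its value contains $q(y)$ for all $y$ in a dense subset of $\pi^{-1}(S)$, hence for all $y$. By (3), it contains $\sum_{F\in S}F\cdot F^\perp$. Each summand has dimension $6h-12$. If $s=6$, the sum is $\operatorname{Sym}^2E\oplus(E\otimes E^\perp)$, of dimension $21+6(2h-6)=12h-15$.

For general $S$, use a chart of $L$ by symmetric $3\times3$ matrices, centred at a point of $S$. The homotheties of this chart come from $Sp(E)\subset G$, and $\rho(aS)=\rho(S)$ for $a\in Sp(E)$.

Near $0$, write $S$ as the graph of a function $\psi$ over its tangent space $S_0$, which is algebraic. Then $\epsilon^{-1}S$ contains the graph of $\epsilon^{-1}\psi(\epsilon\,\cdot)$. As $\epsilon\to0$, these graphs tend to $S_0$ with all derivatives, uniformly on compact sets. The vectors spanning $R_k(y)$ depend continuously on $y$ and on a finite jet of the submanifold. By semicontinuity of rank, $\rho(S)\ge\rho(S_0)$. $\square$

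From now on $S$ is a small ball in $B$, embedded in $L$ by $b\mapsto F_b$.

***Step 5.*** Given $B_1$, there is $y\in Y_S$ with $\gamma=\gamma(y)\in G(\mathbb Q)$ and $\pi(y)\notin B_1$, such that the germ of $\Delta_\gamma$ at $\pi(y)$ lies in no prime divisor along which an element of $\Gamma_g$ ramifies.

*Proof of Step 5.* Let $Y_{\mathbb R}\subset Y_S$ be the set of real frames, given locally by $\gamma\in G(\mathbb R)$. We first show that it is not empty.

Take $x\in D$ satisfying (1), a point $F\in S$, and a real frame $e$ with $e(F)=V$. Then $e(E)=V\oplus\overline V$. So $q(x,e)$ has a non-zero component in $\operatorname{Sym}^2F=T_F^*L$. The stabilizer $U(3)$ of $F$ in $Sp(E_{\mathbb R})$ acts irreducibly on this space. After composing $e$ with a suitable element of $U(3)$, the vector $q(x,e)$ does not vanish on $T_FS$.

Locally, $Y_{\mathbb R}$ is the product of an open set in $G(\mathbb R)$ with a leaf. So it lies in no proper analytic subset of $Y_S$. Hence there are $y_0\in Y_{\mathbb R}$ and $k$ with $\dim R_k(y_0)=\rho(S)$.

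Choose a coordinate ball $U$ around $\pi(y_0)$ in which the nearby $\Delta_\gamma$ are graphs $z_s=\varphi_\gamma(z')$. Near $y_0$, the pair $(\gamma,z')$ gives coordinates on $Y_{\mathbb R}$. Let $j(\gamma,z')\in J^k(U)$ be the $k$-jet of $\Delta_\gamma$ at the point above $z'$.

Differentiating the equation of $\Delta_\gamma$ gives
$$\xi\varphi_\gamma=-\,q(\xi)\big/\partial_{z_s}t(\gamma F_z)\qquad(\xi\in\mathfrak g).$$
So the kernel of $dj$ at $y_0$ consists of the vectors $(\xi,0)$ with $\xi$ real and annihilated by $R_k(y_0)$. It has real dimension at most $\dim_{\mathbb C}G-\rho(S)$. By Step 4,
$$\operatorname{rank}dj\ \ge\ \rho(S)+2s-2\ \ge\ \begin{cases}12g+2s+4&\text{in case a)},\\ 12g+7&\text{in case b)}.\end{cases}$$
The set $\mathcal J$ of Theorem 4 has dimension at most $12g+2s-1$ in case a), and at most $12g-4$ in case b). Since $\mathcal J$ is closed, $j(y)\notin\mathcal J$ on a non-empty open subset of $Y_{\mathbb R}$.

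The $G(\mathbb R)$-orbit of a positive subspace is open in $I$, so $q(y)$ maps $\mathfrak g_{\mathbb R}$ onto $\mathbb C$. Therefore $\pi:Y_{\mathbb R}\to S$ is a submersion, and we can shrink our open set so that its image avoids $B_1$. Finally, $\gamma:Y_{\mathbb R}\to G(\mathbb R)$ is locally a submersion and $G(\mathbb Q)$ is dense in $G(\mathbb R)$. So the open set contains a point with $\gamma$ rational. $\square$

***Step 6.*** For $y=(x,e)$ as in Step 5, the germ $\Delta_\gamma$ lies in a prime divisor $\Delta\subset B$ along which some element of $\Gamma_h$ is ramified.

*Proof of Step 6.* The submanifold $\gamma S$ is transversal to $\Sigma$. So near $x$, the set $\mathcal Z=P^{-1}(\gamma S)$ is a smooth double cover of $S$, branched along $\Delta_\gamma$. We take $\mathcal Z$ to be a polydisc centred at $x$, with covering map
$$(u,z')\mapsto b=(t,z')=(u^2,z').$$
At each point of $\mathcal Z$, a fixed multiple of $\gamma|_E$ is an integral morphism of Hodge structures. It defines a homomorphism $J(C)\to X_b$. Composing with $p\mapsto(2h-2)p-K_C$ gives a morphism $f:C\to X_b$. The map $\lambda=f^*$ is a fixed non-zero multiple of $\gamma|_E$.

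The relative scheme of homomorphisms $J(C)\to X_b$ is locally of finite type over $M\times B$. Near the homomorphism attached to $x$, its points are the pairs $(C,b)$ with $\gamma F_b\subset H^{1,0}(C)$, that is, the points of $\mathcal Z$. Thus $\mathcal Z$ is a Euclidean open subset of an irreducible variety generically finite over $B$, and the family of maps $f$ is algebraic.

In particular, $\Delta_\gamma$ lies in a prime divisor $\Delta$, and the cycles $Z_{u,z'}=f_*[C]$ define a class in $\Gamma_h$. In the notation of Remark 1, with $\Delta'$ above $u=0$, the generator $\sigma$ induces $u\mapsto-u$.

Suppose that this class is unramified along $\Delta$. Then $Z_{u,z'}-Z_{-u,z'}$ vanishes in $A_1(X_b)$ for all $(u,z')$ in a non-empty open subset of $\mathcal Z$.

Identify all the $X_b$ with one real torus $\mathbb T$, so that elements of $\bigwedge^\bullet E$ are constant forms on it. Trivialize the family of curves differentiably. We obtain a smooth map $f:\mathcal Z\times C\to\mathbb T$. Let $\alpha_1(b),\alpha_2(b),\alpha_3(b)$ be a holomorphic basis of $F_b$, and put $\Phi_b=\alpha_1\wedge\alpha_2\wedge\alpha_3$.

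Let $\Psi(u,z')\in(\bigwedge^3E)^*$ be integration over $f(\ell\times C)$, where $\ell$ is any path from $x$ to $(u,z')$. Set
$$\chi(u,z')=\Psi(u,z')(\Phi_b),\qquad w(u,z')=\chi(u,z')-\chi(-u,z').$$
Any two of the $\alpha_i(b)$ pull back to holomorphic forms on the curve, so their wedge product vanishes there. Hence $(d\Psi)(\Phi_b)=0$, and
$$d\chi=\Psi(d\Phi_b).\tag{4}$$
In particular, $\chi$ and $w$ are holomorphic.

Now $w$ is the integral of $\Phi_b$ over a chain bounded by $Z_{u,z'}-Z_{-u,z'}$. An algebraically trivial one-cycle bounds a chain supported on a complex surface, where $\Phi_b$ vanishes. So on our open set, $w$ is at each point a period of $\Phi_b$ over some class in $H_3(\mathbb T,\mathbb Q)$. By Baire's theorem and analytic continuation, one class works on all of $\mathcal Z$. Such a period is even in $u$, while $w$ is odd. Therefore $w=0$.

We reach a contradiction by computing the leading term of $w$. Restrict to $z'=0$ and real $u$, and let a dot denote $\partial_t$ at $t=0$. Since $\Psi(x)=0$, formula (4) gives
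$$w=\tfrac43\,c\,u^3+O(u^4),\qquad c=\int_C\iota_{\partial_u}f^*\dot\Phi .$$
At $u=0$, put $\omega_i=f^*\alpha_i|_C$ and $\phi_i=\alpha_i(\partial_uf)$. The $\omega_i$ form a basis of $V$, and the $\phi_i$ are smooth functions on $C$. Define $\eta_1=\phi_3\omega_2-\phi_2\omega_3$, and define $\eta_2,\eta_3$ by cyclic permutation. Expanding $\dot\Phi$, we find
$$c=\sum_i\int_Cf^*\dot\alpha_i\wedge\eta_i .$$

The holomorphic forms $\omega_{i,u}=f_u^*\alpha_i(u^2,0)$ have derivative $d\phi_i$ at $u=0$. Differentiating $\omega_{2,u}\wedge\omega_{3,u}=0$ gives $d\eta_1=0$, and likewise $d\eta_2=d\eta_3=0$. The $\eta_i$ have type $(1,0)$, so they are holomorphic.

By their definition, $\sum\omega_i\eta_i=0$ as a quadratic differential. Hence
$$\tilde q=\sum\omega_i\cdot\eta_i\ \in\ \ker m=\mathbb C\,q_x .$$
Moreover, $c=\sum\langle\lambda\dot\alpha_i,\eta_i\rangle$ is the value of $\tilde q$ on the tangent vector $\partial_t$ of $\gamma S$. This vector is transversal to $\Sigma$. So $c\ne0$, provided that $\tilde q\neq0$.

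Suppose $\tilde q=0$. Then $\sum\omega_i\otimes\eta_i\in\bigwedge^2V$. So there are constants $a_i$ with
$$(\phi_i-a_i)\,\omega_j=(\phi_j-a_j)\,\omega_i\qquad\text{for all } i,j.$$
Since $V$ has no base points, there is a smooth real vector field $v$ on $C$ with $\phi_i-a_i=\omega_i(v)$. Thus $d\phi_i$ is the Lie derivative of $\omega_i$ along $v$.

After we change the trivialization by the flow of $-v$, the forms $\omega_{i,u}$ are constant to first order. They have no common zero, so they determine the complex structure. The Kodaira–Spencer class of $\partial_u$ therefore vanishes. But $\partial_u$ spans $\ker dP$, and $dP$ is injective on vertical vectors by Remark 3. This is impossible.

Hence $\tilde q\ne0$, so $c\ne0$, contradicting $w=0$. $\square$

Steps 5 and 6 give (★), and Theorem 5 follows from Step 1. $\square$
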